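\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\tr}{tr}
\newcommand{\Ao}{\mathring{A}}
\newcommand{\Ko}{\mathring{K}}
\newcommand{\nb}{\nabla^{\sigma}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\begin{document}

\title{Existence for a modified inverse mean curvature vector flow of spacelike surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The inverse mean curvature vector flow of surfaces in a spacetime increases the Hawking mass, but it is forward-backward parabolic. We add a timelike term which cancels the backward mode and preserves both the area law and the monotonicity. The resulting family contains the uniformly area expanding straight out flows. We prove that each of these flows has a unique short-time solution from any closed spacelike surface with spacelike mean curvature vector, in any spacetime. For large, nearly round spheres in an asymptotically flat spacetime, we prove that the straight out flow exists for all time and is asymptotically conical.
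\end{abstract}

\section{Introduction}

Geroch \cite{Geroch} observed that the Hawking mass increases along inverse mean curvature flow in a $3$-manifold of non-negative scalar curvature, and Huisken and Ilmanen \cite{HI} turned this into a proof of the Riemannian Penrose inequality. For a closed spacelike surface $F:\Sigma\to N$ in a $4$-dimensional spacetime, the direct analogue is the inverse mean curvature vector flow
\begin{equation}\label{imcv}
\frac{\partial F}{\partial t}=-\frac{\vec H}{\ip{\vec H}{\vec H}} .
\end{equation}
Frauendiener \cite{Frauendiener} showed that the Hawking mass is non-decreasing along (\ref{imcv}) under the dominant energy condition. However, the normal bundle is Lorentzian, and (\ref{imcv}) is a forward heat equation in one normal direction and a backward one in the other.

Bray, Hayward, Mars and Simon \cite{BHMS} considered all spacelike flows for which the area form grows like $e^t$. Write $\vec H=-h\nu_H$ with $h>0$ and $\nu_H$ a unit vector, and let $e_H$ be the future unit normal orthogonal to $\nu_H$. These \emph{uniformly area expanding} flows are
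\begin{equation}\label{uae}
\frac{\partial F}{\partial t}=\frac1h\left(\nu_H+\beta e_H\right),\qquad |\beta|<1 .
\end{equation}
Several conditions on $\beta$ make the Hawking mass monotone \cite{MMS,BHMS,BJ,BJM}. One of them can be imposed on every surface: the connection form of the normal bundle, in the frame adapted to the velocity, should be divergence-free. The flow is then called \emph{straight out} \cite{BJM,Xu}.

What has been missing is an existence theorem. It was found in \cite{BHMS} that (\ref{uae}) is again a forward-backward system, with local existence available for the limiting null flows. Xu \cite{Xu} constructed special spacetimes in which (\ref{imcv}) can be solved. Huisken and Wolff \cite{HW} note that these flows have a monotone Hawking mass but no existence proof, and they study a different flow inside a fixed slice. The monotonicity results of \cite{BJ,BJM} and the recent one of \cite{PD} assume that a smooth flow is given. So the following problem has remained open. Given a closed spacelike surface with spacelike $\vec H$ in a spacetime with the dominant energy condition, is there a spacelike uniformly area expanding flow starting from it along which the Hawking mass is non-decreasing? In particular, does the straight out flow exist?

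In this paper we answer both questions affirmatively. Our model is Grigorian's treatment \cite{Grigorian} of the Laplacian coflow of $G_2$-structures, which is also a monotone flow with an indefinite symbol. He traced the wrong sign to a single scalar mode. He corrected it by a term built from the dual form, which leaves the cohomology class unchanged, and then applied the Nash--Moser theorem as in \cite{Hamilton3,BryantXu}. Here the bad mode is the timelike displacement. The dual of $\vec H$ in the normal bundle is a multiple of $e_H$, and adding it to the velocity leaves the area law unchanged. We therefore consider
\begin{equation}\label{modflow}
\frac{\partial F}{\partial t}=-\frac{\vec H}{h^2}+\frac{\tanh(\kappa+\vartheta)}{h}\,e_H,\qquad
(\lambda-\Delta)\vartheta=\dv\alpha_H,\quad \int_\Sigma\vartheta\,d\mu=0 .
\end{equation}
Here $\alpha_H$ is the connection form of $(\nu_H,e_H)$, $\lambda\geq0$ is a constant, and $\kappa(t)$ is any smooth function. The straight out flows are the case $\lambda=0$. For $\kappa=0$, the velocity of a given surface tends to that of (\ref{imcv}) as $\lambda\to\infty$.

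The function $\vartheta$ depends on the surface to second order, so it changes the principal symbol. This is why the obstruction in \cite{BHMS} does not apply. In contrast to \cite{Grigorian}, the correction cancels the bad eigenvalue instead of reversing it, and the linearization becomes a heat equation coupled to ordinary differential equations in Sobolev spaces. A coupling of this kind was recently used for the Schouten flow in \cite{CM}. The role of $\lambda$ resembles the pseudo-parabolic regularization of backward diffusion \cite{NP}.

We prove that (\ref{modflow}) has a unique short-time solution for all $\lambda$, $\kappa$ and all initial surfaces as above, with no symmetry, smallness or analyticity assumption (Theorem \ref{thmshort}). We also prove that the straight out flow of a large, nearly round sphere in an asymptotically flat spacetime exists for all time (Theorem \ref{thmlong}).

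Section \ref{secsurf} fixes notation, and Section \ref{secdef} gives the variation formulas. In Section \ref{secuae} we recall the evolution of the Hawking mass and locate the backward mode. The modified flow is linearized in Section \ref{secmod}, and Sections \ref{secshort} and \ref{seclong} contain the two existence theorems.

\section{Spacelike surfaces and the Hawking mass}\label{secsurf}

Let $(N,\bar g)$ be a smooth time-oriented $4$-manifold of signature $(-+++)$. We write $\bar\nabla$ for its connection, $\bar R(X,Y)=[\bar\nabla_X,\bar\nabla_Y]-\bar\nabla_{[X,Y]}$ for its curvature, and $G$ for its Einstein tensor. The \emph{dominant energy condition} says that $G(X,Y)\geq0$ for future causal $X,Y$.

Let $\Sigma$ be a closed connected surface and $F:\Sigma\to N$ a spacelike immersion, with $F_i=\partial_iF$. The induced metric $g$ has area form $d\mu$, Gauss curvature $\mathcal K$ and Laplacian $\Delta=\dv\nabla$. The mean value of a function $u$ with respect to $d\mu$ is denoted by $[u]$. A \emph{normal frame} is an orthonormal pair $(\nu,e)$ of normal fields with $e$ future timelike. It defines symmetric tensors $A,K$ and a $1$-form $\alpha$ by
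\begin{equation}\label{weingarten}
\bar\nabla_i\nu=A_i^{\,j}F_j+\alpha_ie,\qquad \bar\nabla_ie=K_i^{\,j}F_j+\alpha_i\nu .
\end{equation}
Let $H=\tr A$ and $P=\tr K$, and let $\Ao,\Ko$ be the trace-free parts. The mean curvature vector is $\vec H=-H\nu+Pe$. The Gauss, Codazzi and Ricci equations give
\begin{align}
2\mathcal K&=\bar S+H^2-P^2-|A|^2+|K|^2,\label{gauss}\\
\dv\Ao&=\tfrac12dH+K(\alpha)-P\alpha+\text{curvature of }\bar g,\label{codazzi}\\
(d\alpha)_{ij}&=\Ao_i^{\,k}K_{kj}-\Ao_j^{\,k}K_{ki}+\text{curvature of }\bar g,\label{ricci}
\end{align}
where $\bar S=g^{il}g^{jk}\ip{\bar R(F_i,F_j)F_k}{F_l}$. The last two are obtained by differentiating (\ref{weingarten}).

\begin{definition}
The immersion $F$ is \emph{admissible} if $h^2=\ip{\vec H}{\vec H}>0$ everywhere. Its \emph{Hawking mass} is
\[
m=(16\pi)^{-3/2}|\Sigma|^{1/2}\Big(16\pi-\int_\Sigma h^2\,d\mu\Big).
\]
\end{definition}

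For admissible $F$, every normal frame with $H>0$ is a boost of $(\nu_H,e_H)$:
\begin{equation}\label{boost}
\nu=\cosh\theta\,\nu_H+\sinh\theta\,e_H,\qquad e=\sinh\theta\,\nu_H+\cosh\theta\,e_H .
\end{equation}
In this frame
\begin{equation}\label{boost2}
H=h\cosh\theta,\qquad P=h\sinh\theta,\qquad \alpha=\alpha_H+d\theta .
\end{equation}
Throughout we put $f=1/H$ and $\beta=\tanh\theta=P/H$. Then (\ref{uae}) reads $\partial_tF=f\nu$, and the flow is straight out when $\dv\alpha=0$.

\section{Deformations of $F$}\label{secdef}

Consider a family of spacelike immersions with normal velocity $V=a\nu+be$, where $(\nu,e)$ is any smooth family of normal frames. Let $D_t$ be the covariant time derivative. Define $\gamma$ by $(D_t\nu)^\perp=\gamma e$, and set
\[
u=da+b\alpha,\qquad v=db+a\alpha,\qquad S=aA+bK .
\]

\begin{proposition}\label{propvar}
We have $\partial_tg=2S$, $D_t\nu=-u^\sharp+\gamma e$, $D_te=v^\sharp+\gamma\nu$, and
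\begin{align}
\partial_tA_{ij}&=-\nabla_iu_j-\alpha_iv_j+\gamma K_{ij}+A_i^{\,k}S_{kj}+\ip{\bar R(V,F_i)\nu}{F_j},\label{dA}\\
\partial_tK_{ij}&=\nabla_iv_j+\alpha_iu_j+\gamma A_{ij}+K_i^{\,k}S_{kj}+\ip{\bar R(V,F_i)e}{F_j},\label{dK}\\
\partial_t\alpha_i&=\partial_i\gamma-K_i^{\,j}u_j-A_i^{\,j}v_j-\ip{\bar R(V,F_i)\nu}{e}.\label{dalpha}
\end{align}
If $R_\nu(V)$ and $R_e(V)$ denote the traces of the curvature terms in (\ref{dA}) and (\ref{dK}), then
\begin{align}
\partial_tH&=-\dv u-\ip{\alpha}{v}+\gamma P-\ip{A}{S}+R_\nu(V),\label{dH}\\
\partial_tP&=\dv v+\ip{\alpha}{u}+\gamma H-\ip{K}{S}+R_e(V).\label{dP}
\end{align}
\end{proposition}

\begin{proof}
By (\ref{weingarten}), $D_tF_i=\bar\nabla_iV=u_i\nu+v_ie+S_i^{\,j}F_j$. This gives $\partial_tg$. Differentiating $\ip{\nu}{F_i}=\ip{e}{F_i}=0$ gives $D_t\nu$ and $D_te$. Now differentiate
\[
A_{ij}=\ip{\bar\nabla_i\nu}{F_j},\qquad K_{ij}=\ip{\bar\nabla_ie}{F_j},\qquad \alpha_i=-\ip{\bar\nabla_i\nu}{e},
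\]
using $D_t\bar\nabla_i=\bar\nabla_iD_t+\bar R(V,F_i)$. This gives (\ref{dA})--(\ref{dalpha}). The last two formulas follow by taking traces, since $\partial_tg^{ij}=-2S^{ij}$.
\end{proof}

For admissible surfaces $h^2\partial_t\theta=H\partial_tP-P\partial_tH$. Hence
\begin{equation}\label{dtheta}
\partial_t\theta=\gamma+h^{-2}(H\Delta b+P\Delta a)+\text{l.o.t.},
\end{equation}
where the lower order terms are of order at most one in $(a,b)$ and do not involve $\gamma$.

\section{Uniformly area expanding flows}\label{secuae}

The following formula is known \cite{MMS,BHMS,BJM}. We derive it in our conventions because the sign of its last term matters.

\begin{proposition}\label{propmass}
Along a flow $\partial_tF=f\nu$ of admissible surfaces, $\partial_td\mu=d\mu$ and
\begin{equation}\label{dm}
\frac{dm}{dt}=\frac{|\Sigma|^{1/2}}{(16\pi)^{3/2}}\Big(4\pi\big(2-\chi(\Sigma)\big)+\int_\Sigma(Q+2\beta\dv\alpha)\,d\mu\Big),
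\end{equation}
where
\[
Q=2G(e,e-\beta\nu)+|\Ao|^2-2\beta\ip{\Ao}{\Ko}+|\Ko|^2+2\big(|d\log H|^2-2\beta\ip{\alpha}{d\log H}+|\alpha|^2\big).
\]
Under the dominant energy condition, $Q\geq0$.
\end{proposition}

\begin{proof}
Take $a=f$ and $b=0$ in Proposition \ref{propvar}. Then $\tr S=1$, which gives the area law. In $\partial_th^2=2H\partial_tH-2P\partial_tP$ the terms with $\gamma$ cancel, leaving
\begin{align*}
\partial_th^2={}&-2H\Delta f-2|\alpha|^2-2|A|^2+2R_\nu(\nu)\\
&-2\beta\dv\alpha+4\beta\ip{\alpha}{d\log H}+2\beta\ip{A}{K}-2\beta R_e(\nu).
\end{align*}
We have $2R_\nu(\nu)=\bar S-2G(e,e)$ and $R_e(\nu)=-G(e,\nu)$. Also $\int H\Delta f\,d\mu=\int|d\log H|^2d\mu$, and
\[
|A|^2-2\beta\ip{A}{K}+|K|^2=|\Ao|^2-2\beta\ip{\Ao}{\Ko}+|\Ko|^2+\tfrac12h^2 .
\]
Eliminating $\bar S$ by (\ref{gauss}) and using Gauss--Bonnet, we get
\[
\frac{d}{dt}\int h^2d\mu=4\pi\chi(\Sigma)-\frac12\int h^2d\mu-\int(Q+2\beta\dv\alpha)\,d\mu .
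\]
This gives (\ref{dm}). The last claim holds because $|\beta|<1$.
\end{proof}

Now suppose that $\beta$ is prescribed in advance, and linearize $f\nu$ in the direction $V=a\nu+be$. By Proposition \ref{propvar},
\begin{equation}\label{dvel}
D_V(f\nu)=-f^2(\partial_tH)\,\nu+f\gamma\,e-fu^\sharp .
\end{equation}
Since $\theta$ does not vary, (\ref{dtheta}) gives $\gamma=-h^{-2}(H\Delta b+P\Delta a)+\text{l.o.t.}$ So the second order part of (\ref{dvel}) is
\[
\frac1{h^2}\begin{pmatrix}1&\beta\\-\beta&-1\end{pmatrix}\begin{pmatrix}\Delta a\\ \Delta b\end{pmatrix}.
\]
The eigenvalues of the coefficient matrix are $\pm h^{-2}\sqrt{1-\beta^2}$. This is the forward-backward behaviour found in \cite{BHMS}. It enters only through the scalar $\gamma$, and it disappears if the boost is chosen so that $\gamma$ has order zero in $(a,b)$.

\section{Modified flow}\label{secmod}

Fix $\lambda\geq0$. On an admissible surface the operator
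\[
L\vartheta=-\Delta\vartheta+\lambda\vartheta+[\vartheta]
\]
is self-adjoint and positive definite, and so it is invertible on $C^\infty(\Sigma)$. Put $\vartheta=L^{-1}\dv\alpha_H$. Integration shows that $[\vartheta]=0$, so this is the function in (\ref{modflow}). For $\kappa\in\mathbb R$, let $(\nu,e)$ be the frame (\ref{boost}) with $\theta=\kappa+\vartheta$, and define
\[
\Phi(F,\kappa)=f\nu .
\]
Then (\ref{modflow}) is the equation $\partial_tF=\Phi(F,\kappa(t))$. By (\ref{boost2}), the frame is characterized by
\begin{equation}\label{gauge}
\dv\alpha=\lambda(\theta-\kappa),\qquad [\theta]=\kappa .
\end{equation}
In particular, every smooth straight out flow of admissible surfaces solves (\ref{modflow}) with $\lambda=0$ and $\kappa(t)=[\theta]$.

\begin{theorem}\label{thmmod}
The flow (\ref{modflow}) is spacelike and uniformly area expanding. Under the dominant energy condition, the Hawking mass is non-decreasing along it.

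At any admissible $F$, the linearization of $\Phi$ in the direction $V=a\nu+be+c$, with $c$ tangent, is
\begin{equation}\label{lin}
D_V\Phi=f^2\big(\Delta a+2\ip{\alpha}{db}-P\gamma\big)\nu+f\gamma\,e-f\nabla a+B(a,b,c),
\end{equation}
where
\begin{equation}\label{gamma}
\gamma=L^{-1}\big(E(a,b)+[E'(a,b)]\big).
\end{equation}
Here $B$ is a bundle map and $E,E'$ are linear differential operators of order at most two. Their coefficients are smooth functions of finitely many derivatives of $F$ and $\vartheta$, and of $\kappa$.
\end{theorem}

\begin{proof}
By (\ref{gauge}),
\[
\int\beta\dv\alpha\,d\mu=\lambda\int(\tanh\theta-\tanh\kappa)(\theta-\kappa)\,d\mu\geq0 .
\]
Since $\chi(\Sigma)\leq2$, the first part follows from Proposition \ref{propmass}.

The map $\Phi$ commutes with reparametrizations of $\Sigma$. So a tangential variation contributes $\bar\nabla_c(f\nu)$, which is algebraic in $c$. For a normal variation, (\ref{lin}) follows from (\ref{dvel}) and (\ref{dH}).

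To find $\gamma$, we vary the identity $\dv\alpha=\lambda\vartheta+[\vartheta]$. By (\ref{dalpha}) and $\partial_tg=2S$, the variation of $\dv\alpha$ is $\Delta\gamma+E_1(a,b)$, with $E_1$ of order at most two. By (\ref{dtheta}), the variation of $\vartheta$ is $\gamma+E_2(a,b)$, with $E_2$ of order two. As $[\vartheta]=0$, the variation of $[\vartheta]$ is $[\gamma+E_2+\vartheta\tr S]$. Therefore
\[
L\gamma=E_1-\lambda E_2-[E_2+\vartheta\tr S],
\]
which is (\ref{gamma}).
\end{proof}

Since $L^{-1}$ gains two derivatives, $\gamma$ now has order zero. The remaining first order terms in (\ref{lin}) couple $a$ to $b$ and to $c$, and the smoothing of $a$ will absorb both.

\section{Short-time existence and uniqueness}\label{secshort}

Let $\|\cdot\|_s$ be the $H^s$ norm for a fixed metric on $\Sigma$ and fixed connections. Recall that $H^{k+2}\subset C^k$. We use the Moser inequalities \cite[Chapter 13]{Taylor}
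\begin{equation}\label{moser}
\begin{aligned}
\|uv\|_s&\leq C_s\big(\|u\|_\infty\|v\|_s+\|u\|_s\|v\|_\infty\big),\\
\|D(uv)-uDv\|_0&\leq C_s\big(\|u\|_{C^1}\|v\|_{s-1}+\|u\|_s\|v\|_\infty\big),
\end{aligned}
\end{equation}
where $D$ is a fixed differential operator of order $s$ with scalar symbol. We also use $\|\phi(u)\|_s\leq C_s\|\phi\|_{C^s}(1+\|u\|_s)$, valid for smooth $\phi$ and for $u$ with values in a fixed compact set.

\begin{lemma}\label{lemell}
Let $\mathsf L$ be a linear differential operator of order $k$ on $\Sigma$, whose coefficients $\mathsf c$ are bounded in $C^1$ and whose principal symbol is uniformly injective. Then, with constants depending only on these bounds and on $s$,
\[
\|u\|_{s+k}\leq C_s\big(\|\mathsf Lu\|_s+\|\mathsf c\|_s\|u\|_{C^k}+\|u\|_0\big).
\]
\end{lemma}

\begin{proof}
For $s=0$ this is the usual elliptic estimate. Apply it to the derivatives of $u$ of order at most $s$. By (\ref{moser}), the commutators are bounded by $C_s(\|u\|_{s+k-1}+\|\mathsf c\|_s\|u\|_{C^k})$. The term $\|u\|_{s+k-1}$ is absorbed by interpolation.
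\end{proof}

We use Hamilton's terminology \cite{HamiltonNM}. A continuous map $\mathcal P$ between graded Fr\'echet spaces is \emph{tame} if near each point there is an $r$ such that $\|\mathcal P(y)\|_s\leq C_s(1+\|y\|_{s+r})$ for all large $s$. It is \emph{smooth tame} if it is smooth and all its derivatives are tame. Nonlinear differential operators are smooth tame, and so are compositions of smooth tame maps. A \emph{tame space} is a tame direct summand of the space of exponentially decreasing sequences in a Banach space.

\begin{theorem}[{\cite[II.3.1.1 and III.1.1.1]{HamiltonNM}}]\label{thmNM}
\leavevmode
\begin{enumerate}
\item If a smooth tame family of invertible linear maps has a continuous, tame family of inverses, then the family of inverses is smooth tame.
\item Let $\mathcal P$ be a smooth tame map from an open subset $\mathcal U$ of a tame space to a tame space. Suppose that $D\mathcal P(y)$ is invertible for all $y\in\mathcal U$ and that the family of inverses is smooth tame. Then $\mathcal P$ is locally invertible, with smooth tame local inverses.
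\end{enumerate}
\end{theorem}

In our applications of the first part, continuity of the inverses follows from their tame estimates and the identity $X^{-1}-Y^{-1}=X^{-1}(Y-X)Y^{-1}$.

Fix an admissible $F_0$, and let $\mathcal V=C^\infty(\Sigma,F_0^*TN)$. Write nearby maps as $F=\exp_{F_0}y$, with $y\in\mathcal V$. The flow becomes
\begin{equation}\label{ode}
\partial_ty=\Psi(y,\kappa(t)),\qquad \Psi(y,\kappa)=(d\exp)_y^{-1}\Phi(F,\kappa).
\end{equation}
Let $\mathcal O\subset\mathcal V$ be a small ball around $0$ in the norm $\|\cdot\|_{10}$. For $y\in\mathcal O$ the map $F$ is admissible and $L^{-1}:H^2\to H^4$ is uniformly bounded.

\begin{lemma}\label{lemtame}
The maps $\vartheta$, $\nu$, $e$ and $\Psi$ are smooth tame on $\mathcal O\times\mathbb R$. For $y\in\mathcal O$ and $s\geq2$,
\begin{equation}\label{Linv}
\|L^{-1}k\|_{s+2}\leq C_s\big(\|k\|_s+\|y\|_{s+2}\|k\|_2\big).
\end{equation}
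\end{lemma}

\begin{proof}
Apply Lemma \ref{lemell} to $\lambda-\Delta$, whose coefficients involve two derivatives of $y$. The constant $[L^{-1}k]$ and the norm $\|L^{-1}k\|_{C^2}$ are bounded by $C\|k\|_2$, which gives (\ref{Linv}). By Theorem \ref{thmNM}(1), $L^{-1}$ is a smooth tame family. Since $\dv\alpha_H$ is a differential operator in $y$, the function $\vartheta$ is smooth tame. The other maps are differential operators in $(y,\kappa+\vartheta)$.
\end{proof}

For $T>0$, let $\mathcal F^i=C^i([0,T];\mathcal V)$ for $i=0,1$, graded by
\[
|k|_s=\sup_t\|k\|_s\ \text{ on }\mathcal F^0,\qquad |y|_{1,s}=|y|_s+|\partial_ty|_s\ \text{ on }\mathcal F^1 .
\]
These are tame spaces. Indeed, the spectral projections of $1+\nabla^*\nabla$ onto the intervals $[e^j,e^{j+1})$ exhibit $\mathcal F^i$ as a tame direct summand of the exponentially decreasing sequences in $C^i([0,T];L^2)$. Let $\mathcal U\subset\mathcal F^1$ be the open set of paths in $\mathcal O$, and define
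\[
\mathcal P:\mathcal U\to\mathcal F^0\times\mathcal V,\qquad \mathcal P(y)=\big(\partial_ty-\Psi(y,\kappa),\,y(0)\big).
\]
A path has compact image, so near it the tame estimates for $\Psi$ and each of its derivatives hold uniformly in $t$. Hence $\mathcal P$ is smooth tame.

\begin{lemma}\label{lemlin}
For $y\in\mathcal U$ and $(k,z_0)\in\mathcal F^0\times\mathcal V$, the equation $D\mathcal P(y)z=(k,z_0)$ has a unique solution $z\in\mathcal F^1$. If $z_0=0$ and $k=0$ on $[0,t_1]$, then $z=0$ on $[0,t_1]$. The map $(y,k,z_0)\mapsto z$ is smooth tame.
\end{lemma}

\begin{proof}
Write $z=MZ$, where $Z=(a,b,c)$ is a section of $\mathbb R^2\oplus T\Sigma$ and
\[
MZ=(d\exp)_y^{-1}\big(a\nu+be+dF(c)\big).
\]
The bundle isomorphism $M$ is a smooth tame function of $(y,\kappa)$. Derivatives of $d\exp$, and the term $M^{-1}\partial_tM$, act algebraically on $Z$. So by (\ref{lin}) the equation becomes $\partial_tZ=\mathcal AZ+M^{-1}k$, where
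\begin{equation}\label{system}
\mathcal AZ=\big(f^2\Delta a+2f^2\ip{\alpha}{db},\ 0,\ -f\nabla a\big)+\mathcal BZ .
\end{equation}
Here $\mathcal BZ$ is algebraic and linear in $(Z,\gamma)$, and $\gamma$ is given by (\ref{gamma}).

We work in a small neighbourhood of a given path. By Lemma \ref{lemtame}, there is an $r$ such that the $H^s$ norms of all coefficients are at most $C_sn_s$, where $n_s=1+|y|_{1,s+r}$. We may assume that $n_4$ is bounded on the neighbourhood. From (\ref{moser}) and (\ref{Linv}),
\begin{equation}\label{Bbound}
\|\mathcal BZ\|_s\leq C_s\big(\|Z\|_s+n_s\|Z\|_4\big),\qquad s\geq4 .
\end{equation}
Let $s\geq4$ be even, and use the inner product $(Z,Z')_s=(\Lambda^sZ,\Lambda^sZ')_{L^2}$, where $\Lambda^2=1+\nabla^*\nabla$ for the fixed metric. Put $X=\|Z\|_s+n_s\|Z\|_4$. Commuting $\Lambda^s$ through $f^2\Delta$ by (\ref{moser}) and integrating by parts gives, for some $c_0>0$,
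\[
(f^2\Delta a,a)_s\leq-c_0\|a\|_{s+1}^2+C_s\big(\|a\|_{s+1}+X\big)X .
\]
For the two first order terms,
\begin{align*}
(f^2\ip{\alpha}{db},a)_s&\leq\|f^2\ip{\alpha}{db}\|_{s-1}\|a\|_{s+1}\leq C_sX\|a\|_{s+1},\\
|(f\nabla a,c)_s|&\leq C_s\big(\|a\|_{s+1}+X\big)X .
\end{align*}
Adding these to (\ref{Bbound}) and absorbing $\|a\|_{s+1}$, we obtain
\begin{equation}\label{energy}
(\mathcal AZ,Z)_s\leq C_s\big(\|Z\|_s^2+n_s^2\|Z\|_4^2\big).
\end{equation}
For $s=4$ the right side is at most $C\|Z\|_4^2$. Gronwall's inequality then gives uniqueness, the vanishing on $[0,t_1]$, and a bound for $|Z|_4$. Using this bound in (\ref{energy}) for general $s$, we get
\begin{equation}\label{tamez}
|Z|_s\leq C_s\big(|k|_s+\|z_0\|_s+n_s(|k|_4+\|z_0\|_4)\big).
\end{equation}

For existence, let $\Pi_j$ be the projection onto the first $j$ eigenspaces of $\Lambda^2$. Solve the finite-dimensional system
\[
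\partial_tZ_j=\Pi_j(\mathcal AZ_j+M^{-1}k),\qquad Z_j(0)=\Pi_jM^{-1}z_0 .
\]
Since $\Pi_j$ is orthogonal for every $(\cdot,\cdot)_s$, the bound (\ref{tamez}) holds for $Z_j$ uniformly in $j$. The equation then bounds $\partial_tZ_j$ in every $H^s$. By Arzel\`a--Ascoli, a subsequence converges in every $C^0([0,T];H^s)$. The limit solves the equation, and hence is $C^1$ in time.

Finally, (\ref{tamez}) and the equation give tame bounds for $Z$ and $\partial_tZ$, and so for $z=MZ$. Theorem \ref{thmNM}(1) completes the proof.
\end{proof}

\begin{theorem}\label{thmshort}
Let $F_0:\Sigma\to N$ be a smooth admissible immersion of a closed connected surface in any time-oriented spacetime. Let $\lambda\geq0$, and let $\kappa:[0,\infty)\to\mathbb R$ be smooth. Then (\ref{modflow}) has a smooth admissible solution with $F(0)=F_0$ on some interval $[0,\varepsilon]$. Any two such solutions agree wherever both are defined. If $N$ satisfies the dominant energy condition, the Hawking mass is non-decreasing along the solution.
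\end{theorem}

\begin{proof}
By Lemma \ref{lemlin} and Theorem \ref{thmNM}(2), $\mathcal P$ is locally invertible at every point of $\mathcal U$. Fix a smooth function $\zeta$ with $\zeta=0$ on $[0,1]$ and $\zeta=1$ on $[2,\infty)$, and put $\zeta_\varepsilon(t)=\zeta(t/\varepsilon)$.

For existence, let $\bar y(t)=t\Psi(0,\kappa(0))$, and take $T$ so small that $\bar y\in\mathcal U$. Then $\mathcal P(\bar y)=(k,0)$ with $k(0)=0$. Hence $\zeta_\varepsilon k\to k$ in $\mathcal F^0$ as $\varepsilon\to0$. For small $\varepsilon$ there is thus a path $y$ with $\mathcal P(y)=(\zeta_\varepsilon k,0)$, and it solves (\ref{ode}) on $[0,\varepsilon]$. Since $\Psi$ is smooth, the equation shows that $y$ is smooth in $t$ there.

For uniqueness, let $y_1,y_2$ be two solutions, with $T$ so small that both lie in $\mathcal U$. Their difference is $O(t^2)$ in every $H^s$. So
\[
\tilde y=y_1+(1-\zeta_\varepsilon)(y_2-y_1)
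\]
tends to $y_1$ in $\mathcal F^1$ as $\varepsilon\to0$. We have $\mathcal P(\tilde y)=(\tilde k,0)$, where $\tilde k=0$ on $[0,\varepsilon]$ and $\tilde k\to0$. For small $\varepsilon$, the local inverse at $y_1$ gives a smooth curve $y^\xi=\mathcal P^{-1}(\xi\tilde k,0)$, $0\leq\xi\leq1$, from $y_1$ to $\tilde y$. Its derivative satisfies $D\mathcal P(y^\xi)\partial_\xi y^\xi=(\tilde k,0)$, so it vanishes on $[0,\varepsilon]$ by Lemma \ref{lemlin}. Therefore $y_1=\tilde y=y_2$ on $[0,\varepsilon]$. Repeating this at the last time up to which the solutions agree proves uniqueness.

The statement about the Hawking mass is part of Theorem \ref{thmmod}.
\end{proof}

\section{Long-time behaviour of large spheres}\label{seclong}

In this section $\lambda=0$ and $\kappa=0$. Let $\eta$ be the Minkowski metric on $\mathbb R^4=\{(x^0,x')\}$. Suppose that $N$ contains a region $\{|x'|>R_0,\ |x^0|<|x'|/2\}$ in which $\partial_0$ is future pointing and, for some $\tau>0$,
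\begin{equation}\label{AF}
|\partial^k(\bar g-\eta)|\leq C_k|x'|^{-\tau-k}\qquad\text{for all }k\geq0 .
\end{equation}
No field equations are assumed. Let $\iota:S^2\to\{x^0=0\}$ be the unit sphere, with round metric $\sigma$ and connection $\nb$.

\begin{theorem}\label{thmlong}
There are $\varepsilon_0>0$ and $R_1$ with the following property. Let $R\geq R_1$, and let $x_0:S^2\to\mathbb R^4$ be smooth with $\|x_0-\iota\|_{C^7}\leq\varepsilon_0$. Then the straight out flow with $F(0)=Rx_0$ exists for all $t\geq0$. The maps $R^{-1}e^{-t/2}F(t)$ converge in $C^\infty$ to a spacelike embedding $x_\infty$ into a hyperboloid $\eta(x,x)=\mathrm{const}>0$. Moreover,
\begin{equation}\label{masslimit}
\lim_{t\to\infty}\frac{m(t)}{Re^{t/2}}=\frac{2|\Sigma_\infty|^{1/2}}{(16\pi)^{3/2}}\int_{\Sigma_\infty}|\Ko|^2d\mu ,
\end{equation}
where $\Sigma_\infty=x_\infty(S^2)$ and $K$ is its second fundamental form in the hyperboloid.
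\end{theorem}

For inverse mean curvature flow in Euclidean space, the rescaled limit of a star-shaped surface is round \cite{Gerhardt,Urbas}. Here there is no diffusion in the timelike direction, so the proof must control $K$ by integrating quantities that decay.

Put $\ell=Re^{t/2}$, $x=F/\ell$ and $\rho=\ell^{-\tau}$. We regard $x$ as a surface in the metric $\bar g_t$ with components $\bar g_{\mu\nu}(\ell\,\cdot)$. On a fixed compact neighbourhood $\Omega$ of $\iota(S^2)$, (\ref{AF}) gives $\|\bar g_t-\eta\|_{C^k}\leq C_k\rho$. From now on $g,A,K,H,P,f$ refer to $x$. The components of $\nu$ and $e$, and the quantities $\alpha,\theta,\gamma$, are unchanged by the rescaling.

Let $\cR$ stand for any term that is linear in the Christoffel symbols and curvature of $\bar g_t$ at $x$, with coefficients depending smoothly on $(dx,\nu,e,g,H)$. Proposition \ref{propvar} and $\dv\alpha=0$ give
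\begin{equation}\label{rescaled}
\begin{aligned}
\partial_tx&=f\nu-\tfrac12x, &\partial_t\,dx&=\nu\,df+f\,dx\circ\Ao+fe\,\alpha+\cR,\\
\partial_t\nu&=-dx(\nabla f)+\gamma e+\cR, &\partial_te&=f\,dx(\alpha^\sharp)+\gamma\nu+\cR,\\
\partial_tg&=2f\Ao, &\partial_tK&=\nabla(f\alpha)+\alpha\otimes df+\gamma A+fK\Ao+\cR,
\end{aligned}
\end{equation}
together with
\begin{align}
\partial_t\alpha&=d\gamma-K(df)-fA(\alpha)+\cR,\label{ralpha}\\
\partial_tH&=-\Delta f+\gamma P-f|\Ao|^2-f|\alpha|^2+\cR,\label{rH}\\
\partial_tP&=2\ip{\alpha}{df}+\gamma H-f\ip{\Ao}{K}+\cR .\label{rP}
\end{align}
In particular, the rescaled area form does not depend on $t$.

All norms below are taken with respect to $\sigma$. Let $\hat H$ be the $\sigma$-mean of $H$, and let $p_s=\|(-\Delta_\sigma)^{s/2}H\|_0$. For $s\geq1$ this is equivalent to $\|H-\hat H\|_s$, and $p_{s+1}^2\geq2p_s^2$. Put $w=x-2\nu/\hat H$ and
\begin{gather*}
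U=\big(w,\ dx-d\iota,\ \nu-\iota,\ e-\partial_0,\ g-\sigma,\ \nb g,\ K,\ \hat H-2\big),\\
W=\big(H-\hat H,\ dH,\ \Ao,\ \nb\Ao,\ \alpha,\ \nb\alpha,\ \gamma\big),\\
N_s=1+\|U\|_s+p_s,\qquad q=p_4+\rho .
\end{gather*}
We work under the assumption
\begin{equation}\label{boot}
\|U\|_4+p_4\leq\delta,\qquad\rho\leq\delta ,
\end{equation}
for a small $\delta$. It keeps $x$ admissible and $C\delta$-close to $\iota$ in $C^1$, and hence inside $\Omega$. By the Moser inequalities, it also gives $\|\cR\|_s\leq C_sN_s\rho$. The constants below do not depend on $t$, $R$ or $x_0$.

\begin{lemma}\label{lemW}
If $\delta$ is small enough, (\ref{boot}) implies
\begin{gather}
\|\Ao\|_4+\|\alpha\|_4+\|\gamma\|_4\leq Cq,\label{low}\\
\|W\|_s\leq C_s(p_{s+1}+N_sq),\qquad s\geq4 .\label{high}
\end{gather}
\end{lemma}

\begin{proof}
The round sphere has no non-zero harmonic $1$-forms and no non-zero trace-free, divergence-free symmetric tensors. So for $j\geq1$, a $1$-form $\omega$ and a symmetric tensor $S$,
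\[
\|\omega\|_j\leq C\big(\|\dv_\sigma\omega\|_{j-1}+\|d\omega\|_{j-1}\big),\qquad
\|S\|_j\leq C\big(\|\tr_\sigma S\|_j+\|\dv_\sigma S\|_{j-1}\big).
\]
For $j=3,4$ and small $\delta$, we may replace $\sigma$ by $g$ in the operators on the right. Using (\ref{codazzi}), (\ref{ricci}) and $\dv\alpha=0$, we get
\[
\|\Ao\|_4+\|\alpha\|_4\leq Cq+C\delta\big(\|\Ao\|_4+\|\alpha\|_4\big).
\]
This proves (\ref{low}) for $\Ao$ and $\alpha$.

Since $d\mu$ is constant in time, differentiating $\dv\alpha=0$ gives $\dv(\partial_t\alpha-2f\Ao(\alpha))=0$. By (\ref{ralpha}),
\begin{equation}\label{gammaeq}
\Delta\gamma=\dv Y,\qquad Y=K(df)+fA(\alpha)+2f\Ao(\alpha)+\cR .
\end{equation}
Here $\|Y\|_3\leq Cq$, so $\|d\gamma\|_3\leq Cq$. Next, (\ref{rH}) and (\ref{rP}) give $|\partial_t\theta-\gamma|\leq Cq$ pointwise. The normalization $[\theta]=0$ gives $[\partial_t\theta]=0$, and so $|[\gamma]|\leq Cq$. This proves (\ref{low}).

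For (\ref{high}), consider (\ref{codazzi}), (\ref{ricci}), $\dv\alpha=0$ and $d\tr\Ao=0$ as a linear first order system for $(\Ao,\alpha)$. Its symbol is injective because $\dim\Sigma=2$. Its coefficients are smooth functions of $U$, and its source terms are $\frac12dH+\cR$ and $\cR$. Lemma \ref{lemell} and (\ref{low}) give
\[
\|\Ao\|_{s+1}+\|\alpha\|_{s+1}\leq C_s(p_{s+1}+N_sq).
\]
By (\ref{moser}), $\|\dv Y\|_{s-2}$ has the same bound. Lemma \ref{lemell} applied to (\ref{gammaeq}) then gives this bound for $\|\gamma\|_s$.
\end{proof}

\begin{lemma}\label{lemU}
Let $U'=\partial_tU+(\frac12w,0,\dots,0)$. If $\delta$ is small enough, (\ref{boot}) implies
\begin{align}
\|U'\|_s&\leq C_s(p_{s+1}+N_sq) &&\text{for }s\geq4,\label{dU}\\
\tfrac{d}{dt}p_4^2&\leq-\tfrac14p_5^2+C\rho^2,\label{dp4}\\
\tfrac{d}{dt}p_s^2&\leq-c_0p_{s+1}^2-p_s^2+C_sN_s^2q^2 &&\text{for even }s\geq6,\label{dps}
\end{align}
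where $c_0>0$.
\end{lemma}

\begin{proof}
By (\ref{low}), $\|W\|_\infty\leq Cq$. So by (\ref{moser}) and (\ref{high}), any smooth function of $(U,W)$ and of the point of $S^2$ which vanishes for $W=0$ has $H^s$ norm at most $C_s(p_{s+1}+N_sq)$. Apart from the terms $\cR$, the time derivatives of $dx,\nu,e,g,\nb g$ and $K$ have this form, by (\ref{rescaled}). Also $|\partial_t\hat H|\leq Cq$ by (\ref{rH}), and
\[
\partial_tw+\tfrac12w=(f-1/\hat H)\nu-2\partial_t(\nu/\hat H).
\]
This proves (\ref{dU}).

Write (\ref{rH}) as
\[
\partial_tH=\mathsf a^{ij}\nb_i\nb_jH+J,\qquad \mathsf a=H^{-2}g^{-1}.
\]
Then $J$ is a sum of $\cR$ and of terms of the types $\nb g*dH$, $dH*dH$, $\gamma*K$, $\Ao*\Ao$ and $\alpha*\alpha$, with coefficients depending smoothly on $g$ and $H$. We have $\|\mathsf a-\frac14\sigma^{-1}\|_4\leq C\delta$. Together with (\ref{low}), this gives
\[
\|\partial_tH-\tfrac14\Delta_\sigma H\|_3\leq C(\delta p_5+\rho).
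\]
Hence $\frac{d}{dt}p_4^2\leq-\frac12p_5^2+Cp_5(\delta p_5+\rho)$, and (\ref{dp4}) follows for small $\delta$.

For even $s\geq6$, apply $\Delta_\sigma^{s/2}$ to the equation. By (\ref{moser}), its commutator with $\mathsf a^{ij}\nb_i\nb_j$, applied to $H$, has $L^2$ norm at most $C_s(p_{s+1}+N_sq)$. The same bound holds for $\|J\|_s$, by the first paragraph. Integration by parts gives
\[
\tfrac{d}{dt}p_s^2\leq-2c_0p_{s+1}^2+C_sp_s(p_{s+1}+N_sq).
\]
Now (\ref{dps}) follows from the interpolation inequality $p_s\leq\epsilon p_{s+1}+C_{s,\epsilon}p_4$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thmlong}]
Fix $\delta$ as in the two lemmas. Put $\varepsilon=\varepsilon_0+R^{-\tau}$ and $\omega=\min(1/8,\tau/4)$. For the sphere $\iota$ in Minkowski space, $U=0$ and $H=2$. At $t=0$, the $H^4$ norm of $\vartheta$ is controlled by six derivatives of $x_0$. Therefore $\|U\|_4+p_4\leq C\varepsilon$ at $t=0$.

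Let $[0,T)$ be the maximal interval on which the solution exists and satisfies (\ref{boot}). Since $2\omega p_4^2\leq\frac18p_5^2$, (\ref{dp4}) gives
\[
e^{2\omega t}p_4^2(t)+\frac18\int_0^te^{2\omega t'}p_5^2\,dt'\leq C\varepsilon^2 .
\]
So $q\leq C\varepsilon e^{-\omega t}$ and $\int_0^Tp_5\,dt\leq C\varepsilon$. By (\ref{dU}) with $s=4$,
\begin{equation}\label{integrable}
\int_0^T\|U'\|_4\,dt\leq C\varepsilon .
\end{equation}
The extra term $-\frac12w$ in $\partial_tU$ only decreases the norm, so $\|U\|_4\leq C\varepsilon$. For small $\varepsilon$ this improves (\ref{boot}) by a factor of two.

For even $s\geq6$, put $\mathcal E_s=1+\|U\|_s^2+e^{\omega t}p_s^2$, so that $N_s^2\leq3\mathcal E_s$. By (\ref{dU}) and (\ref{dps}),
\[
\frac{d\mathcal E_s}{dt}\leq-c_0e^{\omega t}p_{s+1}^2+C_s\|U\|_s\,p_{s+1}+C_se^{-\omega t}\mathcal E_s\leq C_s'e^{-\omega t}\mathcal E_s .
\]
Thus $U$ and $H$, and with them $x$ and $\partial_tx$, are bounded in every $H^s$ on $[0,T)$.

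If $T$ were finite, $x(t)$ would converge smoothly as $t\to T$ to an admissible surface that satisfies (\ref{boot}) strictly. Theorem \ref{thmshort} would then continue the solution, contradicting the choice of $T$. Hence $T=\infty$.

By (\ref{integrable}), $w\to0$ and the other components of $U$ converge in $H^4$. The uniform bounds upgrade this to convergence in $C^\infty$. So $x\to x_\infty=2\nu_\infty/\hat H_\infty$, where $\eta(\nu_\infty,\nu_\infty)=1$. The limit is $C^1$-close to $\iota$, so it is a spacelike embedding, and $\nu_\infty$ is the normal of the hyperboloid that contains it. Finally, (\ref{gauss}) and Gauss--Bonnet give
\[
16\pi-\int h^2d\mu=2\int\big(|\Ko|^2-|\Ao|^2\big)d\mu+O(\rho).
\]
Since $\Ao\to0$ and the Hawking mass scales like a length, (\ref{masslimit}) follows.
\end{proof}

The limit (\ref{masslimit}) can be positive. In Minkowski space, let $x$ be an admissible surface in the hyperboloid $\eta(x,x)=1$, and take $\nu=x$. Then $A=g$ and $\alpha=0$, so $F=e^{t/2}x$ is a straight out flow. If the surface is invariant under $x\mapsto-x$, then $\theta$ is odd and $\kappa=0$. If $\Ko=0$, then $P$ is constant by the Codazzi equation, so $e-\frac12P\nu$ is a constant vector and the surface lies in a hyperplane. Hence any small non-planar perturbation of $\iota$ in the hyperboloid with this symmetry has a positive limit in (\ref{masslimit}).

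\section{Concluding remarks}

Every admissible surface in a spacetime with the dominant energy condition is the initial leaf of a spacelike uniformly area expanding flow with non-decreasing Hawking mass. One may take any of the flows (\ref{modflow}), including the straight out flow. Equivalently, the surface bounds an immersed spacelike hypersurface with metric $H^{-2}dt^2+g$, foliated by inverse mean curvature flow, on which the gauge condition (\ref{gauge}) holds.

These results do not prove the Penrose inequality, and they do not give solutions of the unmodified flow (\ref{imcv}). Theorem \ref{thmlong} shows what a global argument must overcome. The straight out flow retains the timelike profile of a surface, and the Hawking mass tends to infinity whenever the limiting surface is not umbilic. To reach the ADM mass, one would have to choose the initial surface so that the limit is round. Two further questions are whether (\ref{modflow}) has a weak formulation in the manner of \cite{HI}, and for which initial surfaces the solutions converge as $\lambda\to\infty$.

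\begin{thebibliography}{99}

\bibitem{BHMS} H.~Bray, S.~Hayward, M.~Mars and W.~Simon, \emph{Generalized inverse mean curvature flows in spacetime}, Comm. Math. Phys. \textbf{272} (2007) 119--138.

\bibitem{BJ} H.~Bray and J.~Jauregui, \emph{Time flat surfaces and the monotonicity of the spacetime Hawking mass}, Comm. Math. Phys. \textbf{335} (2015) 285--307.

\bibitem{BJM} H.~Bray, J.~Jauregui and M.~Mars, \emph{Time flat surfaces and the monotonicity of the spacetime Hawking mass II}, Ann. Henri Poincar\'e \textbf{17} (2016) 1457--1475.

\bibitem{BryantXu} R.~Bryant and F.~Xu, \emph{Laplacian flow for closed $G_2$-structures: short time behavior}, arXiv:1101.2004.

\bibitem{CM} G.~Catino and C.~Mantegazza, \emph{Short-time existence for the Schouten flow}, arXiv:2609.06503.

\bibitem{Frauendiener} J.~Frauendiener, \emph{On the Penrose inequality}, Phys. Rev. Lett. \textbf{87} (2001) 101101.

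\bibitem{Gerhardt} C.~Gerhardt, \emph{Flow of nonconvex hypersurfaces into spheres}, J. Differential Geom. \textbf{32} (1990) 299--314.

\bibitem{Geroch} R.~Geroch, \emph{Energy extraction}, Ann. New York Acad. Sci. \textbf{224} (1973) 108--117.

\bibitem{Grigorian} S.~Grigorian, \emph{Short-time behaviour of a modified Laplacian coflow of $G_2$-structures}, Adv. Math. \textbf{248} (2013) 378--415.

\bibitem{HamiltonNM} R.~Hamilton, \emph{The inverse function theorem of Nash and Moser}, Bull. Amer. Math. Soc. \textbf{7} (1982) 65--222.

\bibitem{Hamilton3} R.~Hamilton, \emph{Three-manifolds with positive Ricci curvature}, J. Differential Geom. \textbf{17} (1982) 255--306.

\bibitem{HI} G.~Huisken and T.~Ilmanen, \emph{The inverse mean curvature flow and the Riemannian Penrose inequality}, J. Differential Geom. \textbf{59} (2001) 353--437.

\bibitem{HW} G.~Huisken and M.~Wolff, \emph{On the evolution of hypersurfaces along their inverse spacetime mean curvature}, arXiv:2208.05709.

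\bibitem{MMS} E.~Malec, M.~Mars and W.~Simon, \emph{On the Penrose inequality for general horizons}, Phys. Rev. Lett. \textbf{88} (2002) 121102.

\bibitem{NP} A.~Novick-Cohen and R.~Pego, \emph{Stable patterns in a viscous diffusion equation}, Trans. Amer. Math. Soc. \textbf{324} (1991) 331--351.

\bibitem{PD} A.~Pe\~nuela Diaz, \emph{Area-constrained Willmore surfaces in Lorentzian manifolds: curvature inequalities and the Hawking quasi-local energy}, arXiv:2609.09416.

\bibitem{Taylor} M.~Taylor, \emph{Partial Differential Equations III: Nonlinear Equations}, Springer, 1996.

\bibitem{Urbas} J.~Urbas, \emph{On the expansion of starshaped hypersurfaces by symmetric functions of their principal curvatures}, Math. Z. \textbf{205} (1990) 355--372.

\bibitem{Xu} H.~Xu, \emph{Uniformly area expanding flows in spacetimes}, Ph.D. thesis, Duke University, 2014.

\end{thebibliography}

\end{document}
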